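\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathscr M}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\dv}{\operatorname{div}}
\begin{document}
\title{The $p$-adic regulator on $K_2$\\ of hyperelliptic arithmetic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bloch and Kato conjectured that $K_2$ of an arithmetic surface spans the Selmer group of $H^1(2)$ of its generic fiber. We prove this for explicit families of hyperelliptic curves over $\Q$ of every genus. For a given odd prime $p$, the result holds for all but finitely many members with good reduction at $p$. As a consequence, the $p$-primary torsion of $H^3_{\cM}(X,\Z(2))$ is finite for their regular models $X$. No modularity of the curves is needed.
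\end{abstract}

\section{Introduction}
Let $C$ be a smooth projective geometrically connected curve of genus $g\geq1$ over $\Q$, and let $X$ be its minimal regular model over $\Z$. We fix an odd prime $p$ and assume
\begin{quote}
($\star$) \emph{$C$ has good reduction at $p$.}
\end{quote}
Put $T:=H^1(C_{\overline\Q},\Z_p)$ and $V:=T\otimes\Q$. In Sato's approach \cite{Sa} to the residue of $\zeta(X,s)$ at $s=2$, two conjectural statements precede any formula for the value:
\begin{itemize}
\item[(A)] $H^3_{\cM}(X,\Z(2))\{p\}$ is finite (\cite{Sa}, hypothesis of Theorem 1.4).
\item[(B)] Some $\Q$-subspace $\Phi$ of $H^2_{\cM}(X,\Q(2))$ gives, through the regulators, a $\Q$-structure on both $H^1_f(\Q,V(2))$ and $H^2_{\mathscr D}(C_{/\R},\R(2))$ (\cite{BK} \S5, \cite{Sa} Conjecture 9.1\,(i)).
\end{itemize}
This paper proves both for infinitely many curves of each genus.

\subsection{Regulators}
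Fix distinct integers $\alpha_0,\dots,\alpha_g$ and put $P(z):=\prod_i(z-\alpha_i)$. Let $U\subset\mathbb A^1_\Q$ be the set of $t\ne0$ for which $tP+4$ is separable. For $t\in U$, let $C_t$ be the smooth projective model of
\begin{equation}\label{family}
 t\,P(z)\,w(w-1)=1 .
\end{equation}
It is birational to $Y^2=tP(tP+4)$, so it has genus $g$. Consider the symbols
\[ \xi_i:=\Big\{\frac{z-\alpha_i}{z-\alpha_0},\ \frac{w-1}{w}\Big\}\qquad(1\leq i\leq g). \]
For an integer $t\in U$ they belong to $H^2_{\cM}(X_t,\Z(2))$, where $X_t$ is the minimal regular model of $C_t$.

\begin{thm}\label{main}
For all but finitely many integers $t\in U$ such that $C_t$ satisfies {\rm($\star$)}, the following hold.
\begin{enumerate}
\item[\rm(1)] The $p$-adic regulators of $\xi_1,\dots,\xi_g$ form a basis of $H^1_f(\Q,V(2))$, and their real regulators form a basis of $H^2_{\mathscr D}(C_{t/\R},\R(2))$.
\item[\rm(2)] $H^3_{\cM}(X_t,\Z(2))\{p\}$ is finite.
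\item[\rm(3)] The index of the $\Z_p$-span of the $\xi_i$ in $H^1_f(\Q,T(2))$ is bounded independently of $t$.
\end{enumerate}
\end{thm}

If $p>g+1$ and the $\alpha_i$ are distinct modulo $p$, then ($\star$) holds for a positive proportion of the integers $t$.

Curves and symbols of this kind, and the independence of their real regulators, are due to Dokchitser, de Jeu and Zagier \cite{DJZ} and to Liu and de Jeu \cite{LJ}. The new assertions are the $p$-adic ones. The closest global results use Euler systems, for modular forms \cite{Ka} and for elliptic curves with complex multiplication \cite{Ki}. For Tate curves over $p$-adic fields, see \cite{As}.

\subsection{Selmer groups}
The independence of the $p$-adic regulators will follow from the open image theorem of Cadoret and Tamagawa \cite{CT}. To see that they span, we need an upper bound for the Selmer group. It is supplied by the following result.

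\begin{thm}\label{selmer}
Suppose that $C$ has an equation $y^2=f(x)$ with $f$ of degree $2g+1$, and satisfies {\rm($\star$)}. Then $H^1_f(\Q,V)=0$ and $\dim H^1_f(\Q,V(2))=g$.
\end{thm}

This vanishing is stated for all varieties in \cite{Sa} Corollary 6.8, but we are unable to use that statement. The proof of \cite{Sa} Theorem 6.6 quotes from \cite{BK} Proposition 5.14\,(ii) that a certain localization map has finite cokernel. By Poitou--Tate duality, this finiteness is equivalent to the vanishing being proved. From \cite{Sa} we therefore use only \S2 and Lemma 7.1, which do not depend on that step.

The key idea of the proof is as follows. A Selmer class defines a homomorphism on $\bigoplus_{D\in X^1}\kappa(D)^\times$ which kills tame symbols. We regard it as real-valued and test it on symbols $\{x-a,u\}$ whose two divisors meet only in points of small norm. There are far more such symbols than unknowns, as in index calculus. A variance computation then shows that the homomorphism essentially factors through the divisor map. This step is in the spirit of Garland's method \cite{Ga2}. The return to Galois cohomology combines a reciprocity argument like that of \cite{Fl} with a density argument from Wiesend's class field theory (see \cite{KeS}).

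Two analytic theorems are used.
\begin{itemize}
\item[(Z1)] There is an absolute constant $c$ such that the $L$-functions of the normalized unitary cuspidal representations of $GL_2/\Q$ of analytic conductor at most $Q$ have altogether $O(Q^{c(1-\sigma)})$ zeros with $\operatorname{Re}s\geq\sigma\geq1/2$ and $|\operatorname{Im}s|\leq Q$ \cite{BTZ}.
\item[(Z2)] Dirichlet $L$-functions have no zeros with $\operatorname{Re}s>7/8$. This is the theorem of the recent preprint \cite{Op}. Any fixed zero-free half-plane would suffice.
\end{itemize}

\subsection{What is not proved}
These results fall short of (A) and (B) for arbitrary curves. Theorem \ref{main} needs a family carrying enough symbols, and its exceptional set depends on $p$. We do not prove that the motivic cohomology groups are finitely generated, nor the Tamagawa number formula for $L(H^1(C),2)$.

\subsection*{Organization of this paper}
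In \S2 we study functions on $C$ whose values at quadratic points have only small prime factors. In \S3 we prove a rigidity property of homomorphisms that kill tame symbols. Theorem \ref{selmer} is proved in \S4, and Theorem \ref{main} in \S5.

\subsection{Notation}
We write $\fT_n(2)$ for the $p$-adic \'etale Tate twist on $X$ of \cite{Sa} \S2. By \cite{Sa} Lemma 7.1\,(2), the complex
\begin{equation}\label{gersten}
 K_2(\Q(C))\xrightarrow{\ \partial\ }\bigoplus_{D\in X^1}\kappa(D)^\times\xrightarrow{\ \dv\ }\bigoplus_{X^2}\Z
\end{equation}
computes $H^m_{\cM}(X,\Z(2))$ for $m=2,3,4$. The element $\beta$ of the summand $\kappa(D)^\times$ is written $(D,\beta)$. The fiber of $X$ at a prime $\ell$ is $Y_\ell$, and $J$ is the Jacobian of $C$. Finally, $v_j$ denotes the $j$-fold convolution of the indicator function of $[1,2]$.

\section{Values with small prime factors}
In \S\S2--4, $C$ is given by $y^2=f(x)$ with $f\in\Z[x]$ of degree $2g+1$. Replacing $x$ by $-x$ if necessary, we assume that the leading coefficient of $f$ is negative. Let $\iota$ be the hyperelliptic involution, which acts on $X$. Fix an even integer $N$ such that $X[1/N]$ is the smooth model defined by this equation.

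\subsection{Two families of divisors}
Put $e:=2g+8$. Let $L$ be the $\Z$-span of the monomials $x^i$ and $x^iy$ whose pole at $\infty$ has order less than $e$. Let $B$ be a parameter tending to infinity, and put
\[ A:=B^{100},\qquad W:=N^{j}\prod_{\ell\leq\log B}\ell\ \leq B^2 . \]
Here $j$ is fixed, and so large that the elements of $(x-1)^{-e/2}N^jL$ vanish along every vertical divisor of $X$ over a prime dividing $N$. All estimates below refer to $B\to\infty$ and are uniform in the varying data.

For $a\in W\Z\cap[A,2A]$, let $D_a\subset X$ be the horizontal curve $x=a$. Its function field $M_a=\Q(\sqrt{f(a)})$ is imaginary quadratic.

Let $\theta$ be a large constant, to be fixed in \S2.3. Let $\cU$ be the set of functions
\[ u=(x-1)^{e/2}+u_1,\qquad u_1\in WL \text{ with all coefficients in }[B^\theta,2B^\theta], \]
for which the monic polynomial $n_u:=u\cdot\iota u\in\Z[x]$ is irreducible. The pairs consisting of a function and one of its zeros form an irreducible variety. So the reducible $n_u$ come from a thin set, and their proportion is at most $B^{-\theta/3}$ for large $\theta$ (\cite{Se} Chapter 13). They are negligible in all that follows.

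Let $D_u$ be the horizontal curve $u=0$. Its function field is $\Q[x]/(n_u)$. The monomial of pole order $e-1$ dominates $u$ in the range $1\ll|x|\ll B^{2\theta}$. Hence each root of $n_u$ is either bounded or of size $\gg B^{2\theta}$, and
\[ n_u(a)\asymp B^b\quad(A\leq a\leq2A),\qquad b:=2\theta+100(e-1). \]
Put $k:=\lfloor2b/3\rfloor$.

Let $Z$ be the set of affine points $\zeta\in Y_\ell(\F_\ell)$ with $y(\zeta)\neq0$, for the primes $\ell\in[B,B^2]$. Put $N\zeta:=\ell$ and $h(\zeta):=\log\ell/\log B\in[1,2]$. The set $Z_a:=Z\cap D_a$ is stable under $\iota$ and consists of split primes of $M_a$. Let $Z_u$ be the set of $\zeta\in Z\cap D_u$ at which $\Z[x]/(n_u)$ is regular. It consists of primes of $\kappa(D_u)$, and it omits only $O(1)$ points of $Z\cap D_u$.

We call $a$ and $u$ \emph{adjacent} if $n_u(a)$ is a product of $k$ distinct primes in $[B,B^2]$, none dividing $f(a)$. There is then a set $a\cdot u\subset Z_a\cap Z_u$ of $k$ points whose sum is the divisor of $u$ in $M_a$, and also the divisor of $x-a$ in $\kappa(D_u)$.

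\subsection{Equidistribution}
For an ideal $\fm$ of $M_a$, let $\Gamma_\fm$ be the quotient of the id\`ele class group by the finite unit id\`eles congruent to $1$ modulo $\fm$. The function $h$ extends to a homomorphism $\Gamma_\fm\to\R$ with compact kernel. Let $d\gamma$ be the Haar measure whose image under $h$ is Lebesgue measure. Put
\[ \mu:=\sum_{\zeta\in Z_a,\ \zeta\nmid\fm}\frac{h(\zeta)}{N\zeta}\,\delta_{[\zeta]},\qquad \mu_0:=1_{[1,2]}(h(\gamma))\,d\gamma . \]

\begin{lem}\label{char}
For every $c_1$ there is $\eta>0$ such that the following holds for all but $B^{52}$ values of $a$. If $N\fm\leq B^{c_1}$, and $\chi$ is a unitary character of $\Gamma_\fm$ with archimedean parameters at most $B^{c_1}$, then
\[ |\widehat\mu(\chi)-\widehat\mu_0(\chi)|\leq B^{-\eta}. \]
\end{lem}
\begin{proof}
The primes of norm in $[B,B^2]$ omitted from $\mu$ have total weight $O(B^{-1/3})$. By the explicit formula, it suffices to show that $L(s,\chi)$ has no zero with $\operatorname{Re}s\geq1-2\eta$ and $|\operatorname{Im}s|\leq B$.

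If $\chi$ factors through the norm, then $L(s,\chi)$ is a product of two shifted Dirichlet $L$-functions, and (Z2) applies. Otherwise it is a shift of the $L$-function of a cuspidal representation of $GL_2/\Q$ of analytic conductor $B^{O(1)}$. Such a representation is induced from at most three quadratic fields. By (Z1), at most $B$ fields are exceptional when $\eta$ is small.

It remains to count the $a$ with a given field $M_a$. Modulo each large prime not dividing its discriminant, these $a$ avoid about half of the residue classes, by Weil's bound. The large sieve shows that there are $O(A^{1/2}\log A)$ of them.
\end{proof}

\begin{lem}\label{disc}
For every $c_2$ there are $c_1$ and $j_0$ with the following property. Let $a$ be non-exceptional in Lemma \ref{char}, let $N\fm\leq B^{c_2}$, and fix $j\geq j_0$. Let $\mathcal D\subset\Gamma_\fm$ be the translate by $\gamma_0$ of a disc about $1\in\mathbb C^\times$ with radius between $B^{-c_2}$ and $B^{-1}$. Then
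\[ \mu^{*j}(\mathcal D)=\big(v_j(h(\gamma_0))+o(1)\big)\operatorname{vol}(\mathcal D). \]
\end{lem}
\begin{proof}
Take a smooth positive definite probability density $\rho$ on $\Gamma_\fm$, supported in the disc of radius $B^{-c_2-1}$. We may assume that $\rho$ and its second derivatives are $B^{O(1)}$, with exponent depending only on $c_2$. Then $\widehat\rho\geq0$ and $\int\widehat\rho\leq B^{O(1)}$. For large $c_1$, the characters with parameters beyond $B^{c_1}$ contribute $o(1)$ to this integral. For the other characters,
\[ |\widehat\mu^{\,j}-\widehat\mu_0^{\,j}|\ll B^{-\eta}|\widehat\mu_0|^2+B^{-j\eta}. \]
We also have $\int|\widehat\mu_0|^2=1$. So, for large $j_0$, Fourier inversion shows that $\mu^{*j}*\rho$ has density $v_j\circ h+o(1)$ uniformly. Compare $\mathcal D$ with slightly larger and slightly smaller discs.
\end{proof}

\subsection{Independence}
We take for $c_2$ a constant that appears in the next proof and does not depend on $\theta$. Let $\cS$ be the set of non-exceptional $a\in W\Z\cap[A,2A]$. Then fix $\theta$ so large that $k\geq j_0+20$. Since $\#\cS\gg B^{98}$, the set $\cS$ is equidistributed in $[A,2A]$ jointly with its residues modulo any three distinct primes in $[B,B^2]$.

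Let $\varrho_a$ be the residue of the zeta function of $M_a$ at $1$, and put
\[ c_a:=\varrho_a\log B\prod_{\fp\mid W}(1-N\fp^{-1})\ \ll\ \log^2B . \]
Put $\omega(a,u):=c_a\prod_{\zeta\in a\cdot u}h(\zeta)$ for adjacent pairs, and $\omega(a,u):=0$ otherwise. For a set $E\subset Z_a$ of at most two points, define
\[ w(a,u;E):=(k-\#E)!\ \omega(a,u)\,1_{E\subset a\cdot u},\qquad
 \mathbf g(E):=v_{k-\#E}\Big(b-\sum_{E}h\Big)\prod_{E}h . \]
We have $w\ll\log^2B$ and $\mathbf g\asymp1$.

\begin{prop}\label{indep}
Let $a_1,\dots,a_r\in\cS$ be distinct, with $r\leq3$. Let $E\subset Z$ consist of at most five points of distinct norms, and suppose that each $E_i:=E\cap Z_{a_i}$ has at most two points. A uniformly chosen $u\in\cU$ vanishes on $E$ with probability $(1+o(1))\prod_E N\zeta^{-1}$. Conditionally on this event,
\[ \mathbb E\prod_{i=1}^r w(a_i,u;E_i)=\prod_{i=1}^r\mathbf g(E_i)+o(1). \]
\end{prop}
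\begin{proof}
The first assertion is clear. Put
\[ q:=\Big|W\prod_E N\zeta\ \prod_if(a_i)\prod_{i<i'}(a_i-a_{i'})\Big|. \]
For integers $\beta_i\in M_{a_i}$, Lagrange interpolation gives an element of $qL$ with values $q^2\beta_i$ on the $D_{a_i}$ and with coefficients at most $B^{O(1)}\max|\beta_i|$. Add this element to $u$, where the $\beta_i$ are independent and uniform subject to $|\beta_i|\leq B^{\theta-c_3}$. For a suitable $c_3$ independent of $\theta$, this changes the conditional law of $u$ by $O(1/B)$.

We may therefore first fix $u$, with values $\beta_i^0\in M_{a_i}$, and then let these values vary independently over discs in $\beta_i^0+q^2O_{M_{a_i}}$. The relative radii of the discs lie between $B^{-c_2}$ and $B^{-1}$, and $q^4\leq B^{c_2}$, for a constant $c_2$ independent of $\theta$.

Let $\mathfrak e_i$ be the product of the primes in $E_i$. Modulo $W$ we have $\beta_i^0\equiv\pm1$. For any other prime $\ell\mid q$, the ideal $\beta_i^0\mathfrak e_i^{-1}$ fails to be prime to $\ell$ with probability $O(1/\ell)$. To see this, vary the constant term of $u$. When $\ell=N\zeta$ with $\zeta\in E$, vary $u$ instead by multiples of $x-x(\zeta)$, $y-y(\zeta)$ and $\ell$. There are $O(\log B/\log\log B)$ such primes, all larger than $\log B$, so the total probability of failure is $o(1)$. A failure at $\ell\notin[B,B^2]$ makes the weight zero. A failure at $\ell\in[B,B^2]$ has probability $O(1/B)$. Thus the failures contribute $o(1)$ to the expectation.

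Assume now that there is no failure, and drop the index $i$. Put $\fm:=q^2\mathfrak e^{-1}$ and $n:=N(\beta^0\mathfrak e^{-1})$. As $\beta$ runs through its disc, $\beta\mathfrak e^{-1}$ runs through the integral ideals prime to $\fm$ with class in a set $\mathcal D$ as in Lemma \ref{disc}. By counting lattice points and using the class number formula, their number is
\[ (1+o(1))\ \varrho_a\prod_{\fp\mid q}(1-N\fp^{-1})\cdot n\log B\cdot\operatorname{vol}(\mathcal D)
 =(1+o(1))\,c_a\,n\operatorname{vol}(\mathcal D). \]
If repeated norms were allowed, the sum of their weights would be
\[ (1+o(1))\ c_a\,n\ \mu^{*(k-\#E_i)}(\mathcal D)\prod_{E_i}h . \]
The terms with a repeated norm are negligible: fix the two primes concerned and apply Lemma \ref{disc} to the others. By the same lemma, the average weight is $\mathbf g(E_i)+o(1)$.
\end{proof}

\section{Rigidity}
Let $\lambda:\bigoplus_{D\in X^1}\kappa(D)^\times\to\R$ be a homomorphism with $\lambda\partial=0$ and $\lambda\iota=-\lambda$.

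The field $M_a$ has finite unit group and finite class group. So there is a unique function $\varphi(a,-)$ on its primes such that
\[ \lambda(D_a,\beta)=\sum_\fp\varphi(a,\fp)\operatorname{ord}_\fp\beta . \]
This function is odd under $\iota$. Likewise, for $\ell\nmid N$, the map $\lambda(Y_\ell,-)$ extends uniquely from principal divisors to divisors of degree zero. We write $\varphi_\ell(\zeta)$ for its value on $\zeta-\infty$.

We give $\zeta\in Z$ the weight $h(\zeta)/N\zeta^2$. The total weight of $Z$ is $1+o(1)$.

\begin{prop}\label{rigid}
For large $B$ there is a function $\psi:Z\to\R$ such that
\begin{enumerate}
\item[\rm(1)] $\varphi(a,\zeta)=\psi(\zeta)$ for all $a\in\cS$ and $\zeta\in Z_a$;
\item[\rm(2)] $\varphi_{N\zeta}(\zeta)=\psi(\zeta)$ for all $\zeta\in Z$ outside a set of weight $o(1)$.
\end{enumerate}
\end{prop}

Define $\psi(\zeta)$ as the average of $\varphi(a,\zeta)$ over the $a\in\cS$ with $\zeta\in Z_a$, and extend $\psi$ by zero to all closed points. It is odd under $\iota$. Replacing $\lambda$ by $\lambda-\psi\circ\dv$, we assume from now on that $\psi=0$. Put
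\[ \Lambda:=\max_{a\in\cS,\ \zeta\in Z_a}|\varphi(a,\zeta)| . \]
Assertion (1) says that $\Lambda=0$.

\subsection{The basic equation}
By Dirichlet's unit theorem we can write
\[ \lambda(D_u,\beta)=\sum_\fp\varphi(u,\fp)\operatorname{ord}_\fp\beta+\sum_{\sigma\mid\infty}\lambda_\sigma\log|\sigma\beta| . \]
The coefficients may be changed by a multiple of the product formula. Put $G_u(a):=\sum_\sigma\lambda_\sigma\log|\sigma x-a|$.

Apply $\lambda$ to $\partial\{x-a,u\}$. The component at $\infty$ is $\iota$-invariant. By the choice of $W$, the vertical part agrees with that of $\partial\{x-a,(x-1)^{e/2}\}$, so it is also $\iota$-invariant. Both are therefore killed by $\lambda$. For adjacent $a$ and $u$ we obtain
\begin{equation}\label{basic}
 F(a,u):=\sum_{\zeta\in a\cdot u}\varphi(a,\zeta)=\sum_{\zeta\in a\cdot u}\varphi(u,\zeta)+G_u(a).
\end{equation}

\subsection{Typical functions}
For fixed $u$, let $m_u$ be the measure on $Z_u$ with masses $h(\zeta)/N\zeta$. Its total mass is $O(1)$. Let $\nu_u$ be the measure on tuples $(a,\zeta_1,\dots,\zeta_k)$ that gives the mass $\omega(a,u)/\#\cS$ to each $a\in\cS$ together with an ordering of $a\cdot u$.

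We use two kinds of probability law on $\cU$. The first is the uniform law. The second is proportional to $w(a_0,u;E_0)$, where $a_0\in\cS$ and $E_0\subset Z_{a_0}$ consists of two points of distinct norms. Distances between measures are taken in total variation.

\begin{lem}\label{typical}
For either kind of law, the following hold with probability $1-o(1)$, uniformly for intervals $I\subset[1,2]$.
\begin{enumerate}
\item[\rm(a)] $m_u\{h\in I\}=|I|+o(1)$.
\item[\rm(b)] The $(\zeta_1,\zeta_2)$-marginal of $1_{a/A\in I}\,\nu_u$ is within $o(1)$ of
\[ |I|\ v_{k-2}\big(b-h(\zeta_1)-h(\zeta_2)\big)\ m_u\otimes m_u . \]
\item[\rm(c)] The $\zeta_1$-marginal of $F\nu_u$ has norm $o(\Lambda)$, and $\int_{a/A\in I}F\,d\nu_u=o(\Lambda)$.
\item[\rm(d)] For a law of the second kind and $\zeta_*\in E_0$, put $\nu_u^*:=N\zeta_*\,1_{\zeta_1=\zeta_*}\,\nu_u$. Then $\int F\,d\nu_u^*=o(\Lambda)$, and the $\zeta_2$-marginal of $\nu_u^*$ is within $o(1)$ of $h(\zeta_*)\,v_{k-2}(b-h(\zeta_*)-h)\,m_u$.
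\end{enumerate}
\end{lem}
\begin{proof}
In the uniform case, omit $a_0$ and $E_0$ from what follows. Let $E\subset Z$ have at most two points. Call $E$ admissible if the points of $E\cup E_0$ have distinct norms and $E\cap Z_{a_0}\subset E_0$. For such $E$, condition on the vanishing of $u$ on $E$. Let $\operatorname{Av}$ denote the average over the $a\in\cS$ with $E\subset Z_a$.

Apply Proposition \ref{indep} to $(a_0)$, $(a_0,a)$ and $(a_0,a,a')$. It shows that
\begin{equation}\label{av1}
 \operatorname{Av}\big(1_{a/A\in I}\,w(a,u;E)\big)-|I|\,\mathbf g(E)
\end{equation}
has mean square $o(1)$. The terms in which two of $a_0,a,a'$ coincide, or in which $Z_a$ or $Z_{a'}$ contains a further point of $E_0$, form a proportion $O(1/B)$. They are negligible because $w\ll\log^2B$.

Next let $\#E\leq1$. Then
\[ w(a,u;E)F(a,u)=w(a,u;E)\sum_{\zeta\in E}\varphi(a,\zeta)
 +(k-\#E)\sum_{\zeta'\in Z_a\smallsetminus E}w(a,u;E\cup\{\zeta'\})\,\varphi(a,\zeta'). \]
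The average of the first term has mean square $o(\Lambda^2)$, by Proposition \ref{indep} and because $\psi=0$. The product of the second terms for $a$ and $a'$ has, up to a constant factor and an error $o(\Lambda^2)$, the expectation
\[ \sum_{\zeta'\in Z_a}\ \sum_{\zeta''\in Z_{a'}}
 \frac{\mathbf g(E\cup\{\zeta'\})\,\varphi(a,\zeta')}{N\zeta'}\cdot
 \frac{\mathbf g(E\cup\{\zeta''\})\,\varphi(a',\zeta'')}{N\zeta''}. \]
Here equal norms, and the $O(1)$ points common to two of the curves, contribute $\Lambda^2B^{-1+o(1)}$. The displayed sum vanishes up to the same error, since $\mathbf g$ depends only on norms and $\varphi(a,-)$ is odd. Hence
\begin{equation}\label{av2}
 \operatorname{Av}\big(w(a,u;E)F(a,u)\big)
\end{equation}
has mean square $o(\Lambda^2)$. If $E=\emptyset$, this remains true with the factor $1_{a/A\in I}$ inserted.

The marginals in (b)--(d) are, up to a factor $1+o(1)$, these averages divided by the norms of the varying points. Each varying point $\zeta$ is a zero of $u$ with probability $(1+o(1))/N\zeta$, and $\sum_ZN\zeta^{-2}=O(1)$. Summing \eqref{av1} and \eqref{av2} over admissible $E$ and applying Markov's inequality gives (b)--(d). Non-admissible sets contribute $B^{-1+o(1)}$, because $u$ has at most $e$ zeros of each norm and $k$ zeros in $Z_{a_0}$.

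The same probabilities show that $m_u\{h\in I\}$ has mean $|I|+o(1)$ and variance $o(1)$, which proves (a). Uniformity in $I$ follows by using a grid whose mesh tends to zero slowly.
\end{proof}

\subsection{A variance argument}
\begin{lem}\label{variance}
Let $u$ satisfy {\rm(a)--(c)}. There are $\kappa,\kappa'\in\R$ such that, after the substitution
\begin{equation}\label{subst}
 \varphi(u,-)\mapsto\varphi(u,-)-\kappa h-\kappa',\qquad
 G_u\mapsto G_u+\kappa\,\frac{\log n_u}{\log B}+k\kappa',
\end{equation}
we have $\sup_{[A,2A]}|G_u|=o(\Lambda)$, and $\varphi(u,-)=o(\Lambda)$ outside a set of $m_u$-measure $o(1)$. If $\Lambda=0$, these estimates mean exact vanishing.
\end{lem}
\begin{proof}
Write $\varphi,G,m,\nu$ for the objects attached to $u$. The substitution preserves \eqref{basic}. The derivative of $G$ is a polynomial of bounded degree divided by $n_u^2$, and $n_u$ varies by a bounded factor on $[A,2A]$. It follows that $G$, as a function of $a/A$, has Lipschitz constant $O(\sup|G|)$.

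Put $\tau(s):=m\{|\varphi|>s\}$, and let $c_4>0$ be a small constant. Suppose that $\tau(s_0)\leq c_4$, and put $s:=s_0+\Lambda$. We show that a substitution with $\kappa,\kappa'=O(s)$ gives the conclusion with $o(s)$ in place of $o(\Lambda)$.

First, $|G|\geq\frac12\sup|G|$ on an interval of length $\gg A$. By (b), some tuple has $a$ in this interval and all $|\varphi(\zeta_i)|\leq s_0$. Hence \eqref{basic} gives $\sup|G|\ll s$.

Next let $s_1$ be a large constant multiple of $s$. If $|\varphi(\zeta_1)|>s_1$, then \eqref{basic} forces $|\varphi(\zeta_i)|>s_0$ for some $i\neq1$. The kernel in (b) is bounded above and below, so
\[ \tau(s_1)\ll\tau(s_1)\,\tau(s_0)+o(1). \]
For small $c_4$, this gives $\tau(s_1)=o(1)$.

Put $\varphi^\flat:=\varphi\,1_{|\varphi|\leq s_1}$ and $S:=\sum_i\varphi^\flat(\zeta_i)+G(a)$. Both $S$ and $F$ are $O(s)$, and they agree outside a set of $\nu$-measure $o(1)$. By (c),
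\begin{equation}\label{small}
 \int S^2\,d\nu=\int SF\,d\nu+o(s^2)=o(s^2).
\end{equation}

On the other hand, (b) determines $\int S^2d\nu$ up to $o(s^2)$. Divide $[1,2]$ into intervals whose length tends to zero slowly. Write $\varphi^\flat=\varphi_1\circ h+\varphi_2$, where $\varphi_1$ is constant on each interval and $\varphi_2$ has $m$-mean zero over each. The cross terms involving $\varphi_2$ are $o(s^2)$, and the variable $a$ is asymptotically independent of each $\zeta_i$. By (a) and (b),
\[ \int S^2d\nu+o(s^2)\ \gg\ \|\varphi_2\|^2_{L^2(m)}+\operatorname{Var}\Big(\sum_i\varphi_1(h_i)\Big), \]
where $(h_i)$ is uniform on the slice $\sum h_i=b$ of $[1,2]^k$.

As a quadratic form on $L^2[1,2]$, this variance is multiplication by a positive continuous function plus a compact operator. Its kernel consists of the affine functions. It therefore dominates a constant multiple of the squared distance from the affine functions. By \eqref{small}, we get $\|\varphi^\flat-\kappa h-\kappa'\|_{L^2(m)}=o(s)$ for some $\kappa,\kappa'=O(s)$. After \eqref{subst}, the estimate \eqref{small} and the Lipschitz bound give $\sup|G|=o(s)$.

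We can now repeat the argument with $s_0$ replaced by $o(s_0+\Lambda)$. This proves the lemma if $\Lambda>0$. If $\Lambda=0$, the successive corrections are summable. Since $Z_u$ is finite, one exceptional set occurs infinitely often, and we pass to the limit.
\end{proof}

The same argument has the following simpler form.

\begin{lem}\label{simple}
Let $\delta$ be a real function on a finite set. Let $(\zeta_1,\dots,\zeta_e)$ be a random exchangeable tuple of its elements whose pair marginals are within $o(1)$ of uniform. If $\sum_i\delta(\zeta_i)=0$ with probability $1-o(1)$, then $\delta$ vanishes on a proportion $1-o(1)$ of the set.
\end{lem}
\begin{proof}
Suppose that $|\delta|>s$ on a proportion at most $1/(2e)$. The tail argument above shows that $|\delta|>es$ on a proportion $o(1)$. For the truncation $\delta^\flat$ at $es$ we get
\[ e\,\|\delta^\flat\|_2^2-o(s^2)\leq\mathbb E\Big(\sum_i\delta^\flat(\zeta_i)\Big)^2=o(s^2). \]
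So $s$ can be replaced by $s/2$, and this can be repeated indefinitely.
\end{proof}

\subsection{Proof of Proposition \ref{rigid}}
(1) Suppose that $\Lambda=|\varphi(a_0,\zeta_0)|>0$. For each $u$ satisfying (a)--(c), make the substitution of Lemma \ref{variance}.

Consider a law of the second kind and a point $\zeta_*\in E_0$. By (d), the measure $\nu_u^*$ has mass $\asymp1$. Outside a set of $\nu_u^*$-measure $o(1)$ we have $\varphi(u,\zeta_i)=o(\Lambda)$ for all $i\geq2$, and then \eqref{basic} reads $F=\varphi(u,\zeta_*)+o(\Lambda)$. Integrating and using (d), we find that $\varphi(u,\zeta_*)=o(\Lambda)$ with probability $1-o(1)$.

Now choose $u$ with weight $w(a_0,u;\{\zeta_0\})$, and choose $\zeta$ uniformly among the other points of $a_0\cdot u$. Given $\zeta$, the law of $u$ is of the second kind, with $E_0=\{\zeta_0,\zeta\}$. So with probability $1-o(1)$, every term on the right of \eqref{basic} for $(a_0,u)$ is $o(\Lambda)$. Since $|F|\leq k\Lambda$, this gives
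\[ \mathbb E\,F(a_0,u)=o(\Lambda). \]
By Proposition \ref{indep}, the law of $\zeta$ is within $o(1)$ of an $\iota$-invariant law. Hence
\[ \mathbb E\,F(a_0,u)=\varphi(a_0,\zeta_0)+o(\Lambda). \]
This is a contradiction for large $B$.

(2) We now know that $\Lambda=0$. Apply Lemma \ref{variance} to a typical $u$ for the uniform law, and absorb $\kappa$ by the product formula. Then $G_u+k\kappa'$ vanishes identically. The functions $1$ and $\log|\sigma x-a|$, for the infinite places $\sigma$, are linearly independent. So $\kappa'=0$, all $\lambda_\sigma$ vanish, and $\varphi(u,-)=0$ outside a set of $m_u$-measure $o(1)$.

Say that $u$ is split at $\ell$ if its reduction $\bar u$ has $e$ zeros $\zeta_1,\dots,\zeta_e\in Z$ with distinct $x$-coordinates. In this case, applying $\lambda$ to $\partial\{\ell,u\}$ gives, for typical $u$,
\[ \sum_i\varphi_\ell(\zeta_i)=\lambda(Y_\ell,\bar u)=\lambda(D_u,\ell)=\sum_i\varphi(u,\zeta_i). \]
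Give the prime $\ell$ the weight $\log\ell/(\ell\log B)$. For all $\ell\in[B,B^2]$ outside a set of weight $o(1)$, the probability that $u$ is split at $\ell$ with $\sum_i\varphi_\ell(\zeta_i)\neq0$ is therefore $o(1)$.

The reduction $\bar u$ is asymptotically uniform among the monic functions with a pole of order $e$ at $\infty$ and no other pole. The split ones correspond to sets of $e$ points as above with $\sum_i(\zeta_i-\infty)=0$ in $J(\F_\ell)$. For each non-trivial character $\chi$ of $J(\F_\ell)$, Weil's theorem gives
\begin{equation}\label{weil}
 \sum_{\zeta\in Y_\ell(\F_\ell)}\chi(\zeta-\infty)=O(\sqrt\ell\,).
\end{equation}
Since $e-2>2g$, any two points extend to $(1+o(1))\,\ell^{\,e-2}/\#J(\F_\ell)$ ordered tuples with sum zero. Hence $u$ is split at $\ell$ with probability $1/e!+o(1)$, and the pair marginals of its zeros are then asymptotically uniform. Lemma \ref{simple} shows that $\varphi_\ell$ vanishes on a proportion $1-o(1)$ of $Y_\ell(\F_\ell)$. \qed

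\section{Vanishing of the Selmer group}
We prove Theorem \ref{selmer}. Let $c\in H^1(\Q,T)$ have image in $H^1_f(\Q,V)$. We must show that $c$ is torsion, so we may replace $c$ by a non-zero multiple.

\subsection{From a Selmer class to a homomorphism}
We have $H^1_f(\Q_p,V)=0$, because $V$ has zero tangent space and, by ($\star$), no invariants. So we may assume that $c$ is unramified at every prime.

Let $\pi:X\to\operatorname{Spec}\Z$ be the structure map, and let $j$ be the inclusion of the generic point of $\operatorname{Spec}\Z$. The map
\[ R^1\pi_*\Z/p^n\longrightarrow j_*(T/p^n) \]
is injective, since $\pi$ has a section. Its cokernel is killed by an integer independent of $n$. At a bad prime, this follows from purity and the fact that the intersection matrix of the fiber has corank one. At $p$, the map is bijective by Raynaud's theorem \cite{Ra}, since $p$ is odd.

The involution $\iota$ acts trivially on $\pi_*\Z/p^n$ and by $-1$ on $R^1\pi_*\Z/p^n$. By the Leray spectral sequence and a passage to the limit over finite groups, a multiple of $c$ lifts to an $\iota$-odd class in $H^2(X,\Z_p)$. We again call this class $c$.

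Compose the cycle map of $H^3_{\cM}(X,\Z(2))$ with the pairings
\[ H^2(X,\Z/p^n)\times H^3(X,\fT_n(2))\longrightarrow\Z/p^n \]
of \cite{Sa} \S2. Then $c$ defines a homomorphism from $\ker(\dv)$ in \eqref{gersten} to $\Z_p$, which kills the image of $\partial$. The image of $\dv$ is free, so this homomorphism extends to
\[ \lambda:\bigoplus_{D\in X^1}\kappa(D)^\times\longrightarrow\Z_p . \]
Since $p$ is odd, we can take $\lambda$ to be $\iota$-odd.

Choose an isomorphism of $\Q$-vector spaces $\Q_p\cong\R$. Proposition \ref{rigid} then applies to $\lambda$, and we regard $\varphi(a,-)$, $\varphi_\ell$ and $\psi$ as $\Q_p$-valued. Because $\lambda$ is $\Z_p$-valued, reduction modulo $\Z_p$ gives characters
\[ \chi_a:\operatorname{Cl}(M_a)\to\Q_p/\Z_p,\qquad \chi_\ell:J(\F_\ell)\to\Q_p/\Z_p \]
induced by $\varphi(a,-)$ and $\varphi_\ell$ respectively.

\subsection{Bounding the characters}
The function $\gamma\mapsto\det(1-\gamma\mid T_pJ)$ is analytic on the image of the Galois group, and it is non-zero on the dense set of Frobenius elements. Its zero set therefore has measure zero. Choose $r$, independent of $B$, such that $p^r$ kills $J(\F_\ell)\{p\}$ for all $\ell$ outside a Chebotarev set $\Sigma$ of density less than $1/10$.

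Each $Z_a$ has at most two points over a prime. So its points over $\Sigma$ have $\mu$-mass at most $1/5+o(1)$. By Proposition \ref{rigid}, for all but a proportion $o(1)$ of the $a\in\cS$, we have
\begin{equation}\label{agree}
 \chi_a(\zeta)=\chi_{N\zeta}(\zeta-\infty)
\end{equation}
outside a set of $\mu$-mass $o(1)$. For these $a$, the character $p^r\chi_a$ is trivial on a set of $\mu$-mass at least $4/5-o(1)$. By Lemma \ref{char}, it is trivial.

Using \eqref{agree} again, we see that $p^r\chi_{N\zeta}(\zeta-\infty)=0$ for all $\zeta\in Z$ outside a set of weight $o(1)$. By \eqref{weil},
\begin{equation}\label{most}
 p^r\chi_\ell=0\quad\text{for all $\ell\in[B,B^2]$ outside a set of weight $o(1)$.}
\end{equation}

\subsection{End of the proof}
The group $\mathrm{CH}_0(X)$ is finite (\cite{Bl}, \cite{KS}). Let $N_0$ be its order.

Let $\ell$ satisfy $p^r\chi_\ell=0$. An element of $H^1(Y_\ell,\mu_{p^n})$ is represented by a function $\beta$ on $Y_\ell$ with $\dv\beta=p^n\mathfrak d$. We have $p^r\lambda(Y_\ell,\beta)\in p^n\Z_p$, since $p^r\chi_\ell(\mathfrak d)=0$.

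Write $N_0\mathfrak d=\dv\varepsilon$ in \eqref{gersten}. Then $N_0(Y_\ell,\beta)-p^n\varepsilon$ lies in $\ker(\dv)$. Its class in $H^3(X,\fT_n(2))$ is, up to sign, $N_0$ times the Gysin image of $\beta$. This follows from the compatibility of the cycle map with the coniveau spectral sequences; see the proof of \cite{Sa} Lemma 7.1\,(3). By the projection formula,
\[ \pm\,p^rN_0\operatorname{tr}\big(c|_{Y_\ell}\cup\beta\big)\equiv p^rN_0\,\lambda(Y_\ell,\beta)\equiv0\pmod{p^n}. \]
By duality on $Y_\ell$, the class $c':=p^rN_0c$ vanishes in $H^1(\F_\ell,T)$.

Represent $c'$ by a cocycle. The set of Galois elements $\gamma$ with $c'(\gamma)\notin(\gamma-1)T$ is open and stable under conjugation. By \eqref{most} and Chebotarev's theorem, it is empty. In particular, $c'$ vanishes on the kernel of the action on $T$, so it is inflated from the image of the Galois group in $GL(T)$. That image contains a non-trivial homothety \cite{Bo}, so its first cohomology with coefficients in $V$ is zero. Thus $c$ is torsion, and $H^1_f(\Q,V)=0$.

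Finally, $V(2)^*(1)\cong V$, and neither $V$ nor $V(2)$ has Galois invariants. The Euler characteristic formula for Selmer groups (\cite{FP} Chapter II) gives
\begin{align*}
 \dim H^1_f(\Q,V(2))-\dim H^1_f(\Q,V)
 &=\dim D_{\rm dR}(V(2))/\mathrm{Fil}^0-\dim H^0(\R,V(2))\\
 &=2g-g .
\end{align*}
This completes the proof of Theorem \ref{selmer}. \qed

\section{Regulators in the family}
We prove Theorem \ref{main}. The point $z=\alpha_0$ is a rational branch point of $Y^2=tP(tP+4)$. Moving it to infinity, we see that Theorem \ref{selmer} applies to each $C_t$ satisfying ($\star$).

\subsection{Integrality}
Let $v$ be a discrete valuation of the function field for which $t$ is integral. If $v(z)<0$, the first entry of $\xi_i$ is a principal unit. If $v(w)<0$, the second entry is a principal unit. Otherwise \eqref{family} shows that both entries are units. So all tame symbols of $\xi_i$ vanish, and $\xi_i\in H^2_{\cM}(X_t,\Z(2))$ for integers $t$.

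\begin{lem}\label{inject}
Under {\rm($\star$)}, the natural map $H^2(X,\Q_p(2))\to H^1(\Q,V(2))$ is injective, and its image lies in $H^1_f(\Q,V(2))$.
\end{lem}
\begin{proof}
Let $S$ consist of $p$ and the bad primes. By purity, restriction to $X[1/S]$ is injective on $H^2(-,\Q_p(2))$, since a finite field has only finitely many roots of unity. We have $H^2(\Z[1/S],\Q_p(2))=0$ by \cite{Ga1} and \cite{Ta}, and $H^0(\Z[1/S],\Q_p(1))=0$. Hence
\[ H^2(X[1/S],\Q_p(2))=H^1(\Z[1/S],V(2)), \]
which proves the injectivity.

For $\ell\neq p$, the group $H^2(X_{\Z_\ell},\Q_p(2))=H^2(Y_\ell,\Q_p(2))$ vanishes by weights. At $p$ there is no condition to check, since the annihilator $H^1_f(\Q_p,V)$ of $H^1_f(\Q_p,V(2))$ is zero.
\end{proof}

\subsection{Specialization}
Let $\varpi:\mathcal C\to U$ be the smooth projective family of the $C_t$, and put $\mathcal T:=R^1\varpi_*\Z_p(2)$. The Galois symbols of the $\xi_i$ have no residues along the sections at infinity. So they define classes $x_i\in H^1(U,\mathcal T)$ that specialize to the $p$-adic regulators.

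These classes are linearly independent over $\Q_p$. Indeed, for small $\epsilon$ the tori
\[ |z-\alpha_j|=|w-1|=\epsilon\qquad(1\leq j\leq g) \]
lie in $\mathcal C(\mathbb C)$, and the logarithmic $2$-form of $\xi_i$ has periods $\pm(2\pi\sqrt{-1})^2\delta_{ij}$ on them. So the $\xi_i$ are independent in $H^2(\mathcal C_{\overline\Q},\Q_p(2))$. Since $H^2(U_{\overline\Q},\Q_p)=0$, the $x_i$ are independent as well.

Together with the action on $\mathcal T$, cocycles for the $x_i$ define a representation
\[ \pi_1(U)\longrightarrow T(2)^g\rtimes GL(T(2)). \]
Let $\Pi$ be its image, and let $\Pi_t\subset\Pi$ be the image of the decomposition group of $t\in U(\Q)$.

We check that the Lie algebra of the image of $\pi_1(U_{\overline\Q})$ is perfect. It is an extension of a semisimple Lie algebra $\mathfrak g$ (\cite{De} \S4.2) by a $\mathfrak g$-submodule of $V^g$. So it suffices to show that $V^{\mathfrak g}=0$. At $t=\infty$, the family degenerates in $\mathbb P^1\times\mathbb P^1$ to the nodal curve $P(z)w(w-1)=0$, whose components are rational. The logarithm of the local monodromy therefore has kernel equal to its image. Thus $V^{\mathfrak g}\subset\mathfrak gV$, and $V^{\mathfrak g}=0$ by semisimplicity.

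Under this perfectness hypothesis, \cite{CT} Theorem 1.1 states that $\Pi_t$ is open in $\Pi$, of bounded index, for all but finitely many $t\in U(\Q)$. For such $t$, both maps in
\[ H^1(\Pi,V(2))\longrightarrow H^1(\Pi_t,V(2))\longrightarrow H^1(\Q,V(2)) \]
are injective. So the $p$-adic regulators of the $\xi_i$ are linearly independent.

\subsection{Proof of Theorem \ref{main}}
(1) By Lemma \ref{inject} and Theorem \ref{selmer}, these $g$ independent classes form a basis of $H^1_f(\Q,V(2))$.

For the real regulator we follow \cite{LJ}. Fix a small $\epsilon$. For large $|t|$, take the loop on $C_t(\mathbb C)$ on which $|z-\alpha_j|=\epsilon$ and $w$ is close to $1$. On it we have $|w-1|\asymp|t|^{-1}$, so the regulator form of $\xi_i$ has period
\[ \pm2\pi\,\delta_{ij}\log|t|+O(1). \]
This matrix is invertible for large $|t|$, and the Deligne cohomology has dimension $g$.

(2) By \cite{Sa} Lemma 7.1\,(3), there are exact sequences of finite groups
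\[ 0\to H^2_{\cM}(X_t,\Z(2))/p^n\to H^2(X_t,\fT_n(2))\to H^3_{\cM}(X_t,\Z(2))[p^n]\to0 . \]
In the limit, the Tate module $T_pH^3_{\cM}(X_t,\Z(2))$ is the cokernel of
\[ H^2_{\cM}(X_t,\Z(2))\,\widehat\otimes\,\Z_p\longrightarrow H^2(X_t,\Z_p(2)). \]
This cokernel is torsion by (1) and Lemma \ref{inject}. A Tate module is torsion-free, so it is zero. Since $H^3_{\cM}(X_t,\Z(2))[p]$ is finite, the whole $p$-primary torsion subgroup is finite.

(3) The group $\Pi$ has only finitely many open subgroups of bounded index. So it suffices to bound the index in terms of $\Pi_t$. The torsion subgroup of $H^1(\Q,T(2))$ is $H^0(\Pi_t,V(2)/T(2))$. Let $p^s$ be its exponent.

Let $x$ be a $\Z_p$-linear combination of the $x_i$ with at least one unit coefficient. Suppose that its specialization is divisible by $p^n$ modulo torsion. Then $p^sx$ vanishes in $H^1(\Q,T(2)/p^n)$. Inflation is injective, so $p^sx$ vanishes in $H^1(\Pi_t,T(2)/p^n)$ and is divisible by $p^n$ in $H^1(\Pi_t,T(2))$. This last module is finitely generated, and the $x_i$ are independent in it. Hence $n$ is bounded in terms of $\Pi_t$. As $H^1_f(\Q,T(2))$ has rank $g$, the index is bounded. \qed

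\end{document}
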